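\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\sa}{\langle}
\newcommand{\da}{\rangle}
\newcommand{\D}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Eigenfunctions on surfaces of nonnegative curvature]{Absence of $L^p$ eigenfunctions on complete surfaces of nonnegative curvature}
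\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $-\Delta u=\la u$, $\la>0$, on a complete noncompact surface of nonnegative curvature, and prove that it has no nontrivial solution in $L^p$ when $0<p\le 4$. This range is optimal. The case $p=2$ settles, in dimension two, Yau's conjecture on the absence of eigenvalues under nonnegative curvature. No symmetry, pole, or bound on the curvature from above is assumed. When the area grows quadratically we also obtain Rellich's sharp lower bound, and show that the spectrum is purely absolutely continuous. The proofs apply the Rellich-Payne-Weinberger identity to vector fields built from the solution itself.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

A basic question about the Laplacian of a noncompact space is whether it has eigenvalues. In $\R^n$ the answer is contained in a theorem of Rellich \cite{Rel}: a nontrivial solution of
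\begin{equation}\label{eq}
-\Delta u=\la u,\qquad \la>0,
\end{equation}
outside a ball satisfies $\int_{R<|x|<2R}|u|^2\ge cR$ for large $R$, and so it is not square integrable. Kato \cite{Ka} extended the absence of positive eigenvalues to Schr\"odinger operators. The critical exponent of integrability for \eqref{eq} is $\frac{2n}{n-1}$, see \cite{BG1}. In the plane it equals $4$, and it is detected by the function
\begin{equation}\label{bessel}
u(x)=J_0(\sqrt\la\,|x|),
\end{equation}
which belongs to $L^p(\R^2)$ for every $p>4$, while $\int_{|x|<R}u^4$ grows like $\log R$.

A conjecture usually attributed to Yau asserts that the Laplacian of a complete noncompact manifold of nonnegative sectional curvature has no $L^2$ eigenfunctions; see \cite{SY, EF} for this problem. The spectrum of such a manifold is $[0,\infty)$ \cite{Wa}, so the question concerns embedded eigenvalues. Rotationally symmetric metrics were treated by Tayoshi \cite{Ta}, Karp \cite{Kar} and Escobar \cite{Es}. Further cases are due to Karp \cite{Kar}, Escobar and Freire \cite{EF}, and Donnelly and Garofalo \cite{DG}. These use global polar coordinates about a pole or a soul. Donnelly \cite{Do} dealt with Euclidean volume growth and quadratic decay of the curvature. The general criteria of Kumura \cite{Ku} and of Ito and Skibsted \cite{IS} require pointwise control of the Hessian of an exhaustion function.

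None of these hypotheses follows from the sign of the curvature, even on a surface. One may think of a convex polyhedron with infinitely many vertices, rounded off at smaller and smaller scales. To our knowledge the conjecture has remained open in dimension two. In this paper we prove it there, in the whole range $0<p\le4$.

We follow the scheme of the recent work \cite{BG2} of Banerjee and Garofalo on the operator $\D(A(x)\nabla u)$ with asymptotically flat coefficients. They insert in the Rellich-Payne-Weinberger identity a substitute for the Euler vector field, fitted to the matrix $A(x)$. This produces monotone functionals on spheres. Positivity at one radius then yields a lower bound at all larger radii, and the absence of $L^p$ solutions follows for $p<\frac{2n}{n-1}$. In our setting there is no asymptotic model to which a vector field could be fitted. We fit it instead to the matrix
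\begin{equation}\label{S}
S=\tfrac12\left(|\nabla u|^2+\la u^2\right)I-\nabla u\otimes\nabla u,
\end{equation}
which depends on the solution. Where the Euler field satisfies $\nabla X=I$, we ask that $\nabla X$ agree with $S$ in part. We do this in two ways: by taking a gradient whose divergence is close to $\tr S=\la u^2$, and by solving
\begin{equation}\label{Z}
\nabla_\tau Z=S\tau
\end{equation}
along a family of closed curves with unit tangent $\tau$. The resulting identities are quartic in $u$, and the curvature enters them undifferentiated and with a favorable sign. For a decaying solution, the first choice leads to $\la^2\int u^4\le\int|\nabla u|^4$, whereas Bochner's formula gives the strict opposite inequality.

Several other ideas have influenced the argument. Multipliers that depend on the solution are the basis of the interaction Morawetz estimates of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, and of the bilinear virial identities of Planchon and Vega \cite{PV}. Integral bounds for the determinant of a divergence-free tensor were studied in flat space by Serre \cite{Se}. The sign that we find for this integral was suggested by the signature of Thurston's area form on convex polyhedra \cite{Th}. The quantity $|\nabla u|^2+\la u^2$ is the classical $P$-function, see \cite{Sp}.

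We now fix the hypotheses. In all that follows, $(M,g)$ is a smooth, connected, complete, noncompact surface without boundary, whose Gauss curvature satisfies
\begin{equation}\label{K}
K\ge0.
\end{equation}
We choose a point $o\in M$, and write $r=d(o,\cdot)$ and $B_R=\{r<R\}$. Our main result is the following.

\begin{thrm}\label{main1}
Let $u$ solve \eqref{eq} on $M$. If $u\in L^p(M)$ for some $0<p\le4$, then $u\equiv0$. In particular, the Laplacian on $L^2(M)$ has no eigenvalues.
\end{thrm}

We deduce Theorem \ref{main1} from a growth estimate at the critical exponent.

\begin{thrm}\label{main2}
Let $u\not\equiv0$ solve \eqref{eq} on $M$. There is $c>0$ such that, for all large $R$,
\begin{equation}\label{goal}
\int_{B_R}|u|^4\ge c\log R.
\end{equation}
\end{thrm}

The function \eqref{bessel} shows that neither theorem can be improved. By Cohn-Vossen's inequality, $\int_MK\le2\pi$. When this inequality is strict we can say more.

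\begin{thrm}\label{main3}
Suppose that $0<\int_MK<2\pi$.
\begin{itemize}
\item[(i)] If $u\not\equiv0$ solves \eqref{eq} on $M$, there is $c>0$ such that $\int_{B_{2R}\setminus B_R}|u|^2\ge cR$ for all large $R$.
\item[(ii)] The spectrum of the Laplacian on $L^2(M)$ is purely absolutely continuous. The spectral measure of every $\vf\in C_0^\infty(M)$ has a locally bounded density on $(0,\infty)$.
\end{itemize}
\end{thrm}

By \cite{Sh}, Theorem \ref{main3} covers every $M$ with quadratic area growth except the Euclidean plane, where it is classical. When $\int_MK=2\pi$, Theorem \ref{main1} shows that the spectrum is purely continuous, but we do not prove that it is absolutely continuous. Our identities are specific to surfaces, and we make no claim in higher dimensions.

\begin{rmrk}\label{R:sharp}
It is not enough to assume \eqref{K} outside a compact set, as a familiar example shows. On $\R\times\mathbb S^1$ take the metric $dt^2+a(t)^2d\vt^2$, where $a=1+\ve\zeta$, $\ve>0$, and $\zeta\in C_0^\infty(\R)$ is nonnegative and nonzero. The curvature is compactly supported and $O(\ve)$. On functions $\psi(t)\cos\vt$ the essential spectrum starts at $1$. On the other hand, $\int(\psi'^2+(a^{-2}-1)\psi^2)\,a\,dt<0$ if $\psi=1$ on the support of $\zeta$ and $\psi$ decays slowly enough. Hence there is an eigenvalue in $(0,1)$.
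\end{rmrk}

The paper is organized as follows. In Section \ref{S:key} we state a weighted inequality and a monotonicity formula, Theorems \ref{key1} and \ref{key2}, and derive the three theorems above from them. The two statements are proved in Section \ref{S:pf}. Section \ref{S:app} contains the results that we quote from the literature, together with some elementary lemmas.

\section{A weighted inequality and a monotonicity formula}\label{S:key}

By separating real and imaginary parts, we may assume that $u$ is real. We set
\begin{equation}\label{PW}
w=|\nabla u|^2,\qquad \sigma=\la u^2,\qquad P=w+\sigma,\qquad W=\tfrac12\,w\nabla P+P\nabla\sigma .
\end{equation}
Along with $S$ in \eqref{S}, we use the stress tensor
\[
T=\nabla u\otimes\nabla u+\tfrac12(\sigma-w)I=\sigma I-S.
\]
Both are symmetric endomorphisms of $TM$ with eigenvalues $\frac12(\sigma\pm w)$. Therefore
\begin{equation}\label{trdet}
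\tr S=\sigma,\qquad \det S=\tfrac14(\sigma^2-w^2),\qquad \|S\|=\|T\|=\tfrac12P,
\end{equation}
where $\|\cdot\|$ is the operator norm. Replacing $g$ by $\la g$ reduces \eqref{eq} to the case $\la=1$ and preserves the total curvature. We use this normalization when convenient.

\begin{dfn}\label{D:E}
For a measurable set $A\subset M$ we let
\[
\E(A)=\int_A\left(|\nabla P|^2+Kw^2\right),\qquad\qquad \kappa(A)=\int_AK.
\]
\end{dfn}

The first key result bounds $\E(B_R)$ by an integral whose weight tends to zero on compact sets as $R\to\infty$.

\begin{thrm}\label{key1}
Let $\la=1$. There is an absolute constant $C$ such that, for every $R\ge2$,
\begin{equation}\label{weighted}
\E(B_R)\le C\int_{B_{3R}}\left(\frac rR\right)^{1/2}u^4 .
\end{equation}
\end{thrm}

For the second result, let $D\subset M$ be a smoothly embedded closed disc with $0<\kappa(D)<2\pi$. Choose an interior point $x_0$ with $K(x_0)>0$, and a diffeomorphism $\Phi$ of the closed unit disc of $\R^2$ onto $D$ with $\Phi(0)=x_0$. For $0<t\le1$ put $D_t=\Phi(\{|y|\le t\})$. We denote by $\tau$ and $\nu$ the unit tangent and the outer unit normal of $\p D_t$. By Lemma \ref{L:Z}, there is exactly one vector field $Z$ on $D\setminus\{x_0\}$ which satisfies \eqref{Z} along every $\p D_t$.

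\begin{dfn}\label{D:F}
For $0<t\le1$ we let
\[
F(t)=\int_{\p D_t}\sa W+4\la\,TZ,\nu\da .
\]
\end{dfn}

\begin{thrm}\label{key2}
The function $F$ is nonnegative and non-decreasing. More precisely,
\begin{equation}\label{mono}
F(t)=\E(D_t)+4\la\int_{D_t}K|Z|^2 .
\end{equation}
\end{thrm}

We will use Theorem \ref{key2} through the following consequence, in which $\Phi$ no longer appears.

\begin{lemma}\label{L:disc}
If $D\subset M$ is a smoothly embedded closed disc with $0<\kappa(D)<2\pi$, then
\begin{equation}\label{disc}
\E(D)\le\frac{\la}{2\sin(\kappa(D)/2)}\left(\int_{\p D}P\right)^2+\int_{\p D}|W| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mono} we have $\E(D)\le F(1)$. We estimate $F(1)$ using $\|T\|=P/2$ and (ii) in Lemma \ref{L:Z}.
\end{proof}

We also need to know that $\E$ controls the solution.

\begin{lemma}\label{L:pos}
Let $\Om\subset M$ be a bounded connected open set with smooth boundary, which contains a point where $K>0$. Let $\Lambda\subset(0,\infty)$ be compact. There is $C>0$ such that every solution of \eqref{eq} with $\la\in\Lambda$ satisfies
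\[
\int_\Om u^4\le C\,\E(\Om).
\]
One constant $C$ serves for all metrics of nonnegative curvature that are close enough to $g$ in $C^2(\overline\Om)$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_0^\infty(\Om)$ such that $0\le\zeta\le1$, $\zeta=1$ on a nonempty open set $O$, and $K\ge k_0>0$ on $\operatorname{supp}\zeta$. Testing \eqref{eq} with $\zeta^4u^3$ and using Young's inequality, we find
\[
\la\int\zeta^4u^4=3\int\zeta^4u^2w+4\int\zeta^3u^3\sa\nabla\zeta,\nabla u\da\le\frac\la2\int\zeta^4u^4+C\int_{\operatorname{supp}\zeta}w^2 .
\]
Hence $\int_OP^2\le C\int_\Om Kw^2$. The Poincar\'e inequality on $\Om$ now gives
\[
\la^2\int_\Om u^4\le\int_\Om P^2\le C\int_\Om|\nabla P|^2+C\int_OP^2\le C\,\E(\Om).
\]
All these constants are uniform in $\la\in\Lambda$ and stable under small $C^2$ changes of the metric.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
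Let $\la=1$. Suppose first that $P$ is constant. The constant is positive because $u\not\equiv0$. By \eqref{loc2} and Lemma \ref{L:vol}, for $R\ge2$ we have
\[
C\int_{B_R}u^4\ge P^2|B_{R-1}|\ge \tfrac1{12}P^2|B_1|(R-1),
\]
which is stronger than \eqref{goal}.

If $P$ is not constant, then $\E(B_{R_0})>0$ for some $R_0\ge2$. Let $R>3R_0$. We apply \eqref{weighted} with radius $s$, and integrate with respect to $ds/s$ over $[R_0,R/3]$. By Fubini's theorem,
\[
\E(B_{R_0})\log\frac{R}{3R_0}\le C\int_{B_R}u^4\left(\int_{r/3}^\infty\Big(\frac rs\Big)^{1/2}\frac{ds}s\right)=2\sqrt3\,C\int_{B_R}u^4 .
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\la=1$ and $u\in L^p(M)$ with $0<p\le4$. By \eqref{loc1} and Proposition \ref{P:CK}, $u$ is bounded. Thus $u\in L^4(M)$, and Theorem \ref{main2} forces $u\equiv0$.

For the last assertion, recall that $-\Delta$ is nonnegative and essentially self-adjoint on $C_0^\infty(M)$. An element of its kernel has zero gradient, and so it vanishes, since $M$ has infinite area by Lemma \ref{L:vol}. Positive eigenvalues are excluded by the case $p=2$.
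\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{P:Hu}, $M$ is diffeomorphic to the plane.

\medskip

\noindent\underline{Proof of (i).} Let $\la=1$. Choose $\Om$ as in Lemma \ref{L:pos}, so large that $u\not\equiv0$ in $\Om$. Then $\E(\Om)>0$ and $\kappa(\Om)>0$. Let $R>2$ be such that $\Om\subset B_R$, and put $A=B_{R+1}\setminus B_R$. Take a smooth function $\eta$ with $\eta=1$ on $B_R$, $\eta=0$ outside $B_{R+1}$, and $|\nabla\eta|\le2$. By the coarea formula, Chebyshev's inequality and Sard's theorem, $\eta$ has a regular value $s\in(0,1)$ such that
\[
\int_{\{\eta=s\}}P\le6\int_AP,\qquad\qquad\int_{\{\eta=s\}}|W|\le6\int_A|W| .
\]
Consider the component of $\{\eta\ge s\}$ that contains $B_R$. Its outer boundary is a smooth Jordan curve in $\{\eta=s\}$, which bounds a closed disc $D\supset B_R$. Since $0<\kappa(\Om)\le\kappa(D)\le\kappa(M)<2\pi$, Lemma \ref{L:disc} gives
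\[
\E(\Om)\le C\left(\int_AP\right)^2+C\int_A|W|,
\]
with $C$ independent of $R$.

Let $N(R)=\int_{B_{R+3}\setminus B_{R-2}}u^2$, and let $A^*$ be the $1$-neighborhood of $A$. By \eqref{loc1} and Proposition \ref{P:CK}, we have $u^2\le CN(R)$ on $A^*$. It follows from \eqref{loc2} that $\int_AP\le CN(R)$ and $\int_A|W|\le CN(R)^2$. We conclude that $N(R)^2\ge\E(\Om)/C$ for all large $R$. For large $R$, the annulus $B_{2R}\setminus B_R$ contains at least $R/6$ disjoint shells of width $5$, and (i) follows.

\medskip

\noindent\underline{Proof of (ii).} Write $g=e^{2\phi}|dz|^2$ on $M=\C$. Let $g_j=e^{2\phi_j}|dz|^2$ be the metrics with conical ends given by Lemma \ref{L:app}, and let $\kappa_j$ be their total curvatures. Fix a real $\vf\in C_0^\infty(M)$ and a compact interval $\Lambda\subset(0,\infty)$. Let $\mu$ be the spectral measure of $\vf$ for $-\Delta_g$, and let $\mu_j$ be that of $\vf_j=e^{\phi-\phi_j}\vf$ for $-\Delta_{g_j}$. We first bound the density of $\mu_j$ on $\Lambda$, uniformly in $j$. In this step all quantities refer to $g_j$.

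For $\la\in\Lambda$, let $U$ be the solution of $(-\Delta-\la)U=\vf_j$ given by Proposition \ref{P:Me}. Since $\vf_j$ is real, $u=\operatorname{Im}U$ solves the homogeneous equation \eqref{eq} on the whole surface. By Stone's formula,
\[
d\mu_j=\frac1\pi\,m_j(\la)\,d\la\quad\text{on }(0,\infty),\qquad\text{where}\quad m_j(\la)=\int u\,\vf_j .
\]
On the conical end, the expansion \eqref{out} gives $\p_\varrho U=i\sqrt\la\,U+O(\varrho^{-3/2})$. It also shows that the tangential gradient of $U$ is $O(\varrho^{-3/2})$, and that $U$ and its first two covariant derivatives are $O(\varrho^{-1/2})$. Hence the quantities \eqref{PW} associated with $u$ satisfy
\[
P=\la|U|^2+O(\varrho^{-2}),\qquad\qquad|W|=O(\varrho^{-2}).
\]
Green's formula therefore yields
\[
m_j(\la)=\lim_{s\to\infty}\operatorname{Im}\int_{\{\varrho=s\}}\overline U\,\p_\varrho U=\frac1{\sqrt\la}\lim_{s\to\infty}\int_{\{\varrho=s\}}P .
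\]
We apply Lemma \ref{L:disc} to the disc bounded by $\{\varrho=s\}$ and let $s\to\infty$. The result is
\[
\E(M)\le\frac{\la^2\,m_j(\la)^2}{2\sin(\kappa_j/2)} .
\]
Fix $\Om\supset\operatorname{supp}\vf$ as in Lemma \ref{L:pos}. Recall that $g_j\to g$ in $C^2(\overline\Om)$ and $\kappa_j\to\kappa(M)\in(0,2\pi)$. By H\"older's inequality and Lemma \ref{L:pos},
\[
m_j(\la)^4\le C\int_\Om u^4\le C\,\E(\Om)\le C\,m_j(\la)^2,
\]
with constants independent of $\la\in\Lambda$ and of large $j$. Thus $m_j\le C$ on $\Lambda$.

It remains to let $j\to\infty$. Multiplication by $e^{\phi_j}$ is a unitary map of $L^2(M,g_j)$ onto $L^2(\R^2)$. It sends $\vf_j$ to the fixed vector $e^\phi\vf$, and $-\Delta_{g_j}$ to $-e^{-\phi_j}\Delta_0e^{-\phi_j}$, where $\Delta_0$ is the Euclidean Laplacian. These operators converge to $-e^{-\phi}\Delta_0e^{-\phi}$ on $C_0^\infty(\R^2)$, which is a common core because all the metrics are complete. By \cite[Theorem VIII.25]{RS} they converge in the strong resolvent sense, and so $\mu_j\to\mu$ weakly. For every open interval $J\subset\Lambda$ we obtain
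\[
\mu(J)\le\liminf_{j\to\infty}\mu_j(J)\le C|J|.
\]
Moreover $\mu(\{0\})=0$ by Theorem \ref{main1}, so $\mu$ is absolutely continuous. A complex $\vf$ is handled through its real and imaginary parts. Since $C_0^\infty(M)$ is dense in $L^2(M)$, the proof is complete.
\end{proof}

\section{Proof of the key theorems}\label{S:pf}

Both theorems come from two pointwise identities, in which $\sigma^2-w^2$ occurs with opposite signs. For a vector field $X$, we regard $\nabla X$ as the endomorphism $v\mapsto\nabla_vX$ of $TM$. We recall that endomorphisms of a two-dimensional space satisfy
\begin{equation}\label{alg}
2\det A=(\tr A)^2-\tr(A^2),\qquad \det(A-B)=\det A+\det B-\tr A\tr B+\tr(BA).
\end{equation}
The first identity combines that of Rellich-Payne-Weinberger with the Ricci identity for the multiplier.

\begin{prop}\label{P:A}
Let $u$ solve \eqref{eq}, let $X$ be a smooth vector field on an open subset of $M$, and put
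\[
Y_X=TX-\tfrac12\big((\D X)X-\nabla_XX\big).
\]
Then
\begin{equation}\label{A}
\D Y_X=\tfrac14(\sigma^2-w^2)+\tfrac12K|X|^2-\det(\nabla X-S).
\end{equation}
\end{prop}

\begin{proof}
From the definition of $T$ we have $\D T=(\Delta u+\la u)\nabla u=0$. Since $T=(\tr S)I-S$ is symmetric, it follows that
\begin{equation}\label{RPW}
\D(TX)=\tr(T\,\nabla X)=\tr S\,\tr\nabla X-\tr(S\,\nabla X).
\end{equation}
This is the Rellich-Payne-Weinberger identity \cite{PW} in differential form. The Ricci identity gives
\[
\D(\nabla_XX)=\tr\big((\nabla X)^2\big)+X(\D X)+K|X|^2 .
\]
Together with the first formula in \eqref{alg}, this shows that
\begin{equation}\label{Ric}
\D\big((\D X)X-\nabla_XX\big)=2\det\nabla X-K|X|^2 .
\end{equation}
We subtract one half of \eqref{Ric} from \eqref{RPW}, and use the second formula in \eqref{alg} with $A=\nabla X$ and $B=S$. We find
\[
\D Y_X=\det S+\tfrac12K|X|^2-\det(\nabla X-S),
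\]
which is \eqref{A}, by \eqref{trdet}.
\end{proof}

The second identity involves only the solution.

\begin{prop}\label{P:B}
If $u$ solves \eqref{eq}, then
\begin{equation}\label{B}
\D W=|\nabla P|^2+Kw^2-2\la(\sigma^2-w^2).
\end{equation}
\end{prop}

\begin{proof}
Let $H=\nabla^2u$, so that $\tr H=-\la u$. Then
\[
\nabla w=2H\nabla u,\qquad\qquad\nabla P=2\big(H-(\tr H)I\big)\nabla u .
\]
By the Cayley-Hamilton theorem, $H^2-(\tr H)H=-(\det H)I$. Hence
\begin{equation}\label{CH}
\sa\nabla w,\nabla P\da=-4w\det H .
\end{equation}
Bochner's formula and \eqref{eq} give
\[
\tfrac12\Delta w=|H|^2-\la w+Kw,\qquad\qquad\tfrac12\Delta\sigma=\la(w-\sigma).
\]
Since $|H|^2=\la\sigma-2\det H$, we obtain $\frac12\Delta P=Kw-2\det H$. In view of \eqref{CH},
\[
\D\big(\tfrac12w\nabla P\big)=\tfrac12\sa\nabla w,\nabla P\da+Kw^2-2w\det H=\sa\nabla w,\nabla P\da+Kw^2 .
\]
We also have
\[
\D(P\nabla\sigma)=\sa\nabla\sigma,\nabla P\da+2\la(w^2-\sigma^2).
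\]
The sum of the last two equations is \eqref{B}.
\end{proof}

The only term left to control is $\det(\nabla X-S)$. We first do so with gradient fields.

\begin{proof}[Proof of Theorem \ref{key1}]
\underline{Step 1:} We show that, for every $s>0$,
\begin{equation}\label{step1}
\int_{B_s}(\sigma^2-w^2)\le C\int_{B_s}\Big(\frac rs\Big)^{1/2}\sigma^2 .
\end{equation}
Let $f\in C_0^\infty(B_s)$ and $X=\nabla f$. The endomorphism $\nabla X-S$ is symmetric, with trace $\Delta f-\sigma$. Therefore
\[
4\det(\nabla X-S)\le(\Delta f-\sigma)^2 .
\]
The field $Y_X$ has compact support in $B_s$. Integrating \eqref{A} over $B_s$ and using \eqref{K}, we find
\begin{equation}\label{any}
\int_{B_s}(\sigma^2-w^2)\le\int_{B_s}(\sigma-\Delta f)^2 .
\end{equation}
By Weyl's lemma, the orthogonal complement of $\Delta C_0^\infty(B_s)$ in $L^2(B_s)$ is the space of square integrable harmonic functions. Let $h$ be the orthogonal projection of $\sigma$ onto this space. Taking the infimum over $f$ in \eqref{any}, we obtain
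\begin{equation}\label{berg}
\int_{B_s}(\sigma^2-w^2)\le\int_{B_s}h^2=\int_{B_s}\sigma h .
\end{equation}

We now use that $M$ is noncompact. If $t\le s/2$, the mean value inequality \eqref{LS} and Lemma \ref{L:vol} give
\[
\int_{B_t}h^2\le C\,\frac{|B_t|}{|B_s|}\int_{B_s}h^2\le C\,\frac ts\int_{B_s}h^2 .
\]
Decomposing $B_s$ into dyadic annuli, we infer
\[
\int_{B_s}\Big(\frac sr\Big)^{1/2}h^2\le\sum_{j\ge0}2^{(j+1)/2}\int_{B_{2^{-j}s}}h^2\le C\int_{B_s}h^2 .
\]
By the Cauchy-Schwarz inequality,
\[
\int_{B_s}h^2=\int_{B_s}\sigma h\le C\left(\int_{B_s}\Big(\frac rs\Big)^{1/2}\sigma^2\right)^{1/2}\left(\int_{B_s}h^2\right)^{1/2}.
\]
This estimate and \eqref{berg} imply \eqref{step1}.

\medskip

\noindent\underline{Step 2:} Let $R\ge2$, and consider
\[
\eta=\frac1R\int_R^{2R}\mathbf 1_{B_s}\,ds .
\]
This is a Lipschitz function, equal to $1$ on $B_R$ and to $0$ outside $B_{2R}$, with $|\nabla\eta|\le1/R$. We multiply \eqref{B} by $\eta$ and integrate by parts. Recalling that $\la=1$, we find
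\[
\E(B_R)\le\frac2R\int_R^{2R}\left(\int_{B_s}(\sigma^2-w^2)\right)ds+\frac1R\int_{B_{2R}\setminus B_R}|W| .
\]
By \eqref{step1}, the first term on the right is at most $C\int_{B_{2R}}(r/R)^{1/2}u^4$. By \eqref{loc2}, the second is at most $C\int_{B_{3R}\setminus B_{R/2}}u^4$. Since $r/R\ge1/2$ on the latter set, \eqref{weighted} follows.
\end{proof}

For the field $Z$, the determinant vanishes identically.

\begin{proof}[Proof of Theorem \ref{key2}]
By \eqref{Z}, the vector $\tau$ lies in the kernel of $\nabla Z-S$. Hence $\det(\nabla Z-S)=0$ on $D\setminus\{x_0\}$. Adding $8\la$ times \eqref{A} to \eqref{B}, we obtain on this set
\begin{equation}\label{master}
\D(W+8\la Y_Z)=|\nabla P|^2+Kw^2+4\la K|Z|^2 .
\end{equation}
We next compute the flux of $Y_Z$. For any endomorphism $A$ one has
\[
\big\sa(\tr A)Z-AZ,\nu\big\da=\sa Z,\nu\da\sa A\tau,\tau\da-\sa Z,\tau\da\sa A\tau,\nu\da .
\]
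The right-hand side depends on $A$ only through $A\tau$. It thus takes the same value for $A=\nabla Z$ and for $A=S$, that is,
\[
\big\sa(\D Z)Z-\nabla_ZZ,\nu\big\da=\sa TZ,\nu\da .
\]
It follows that $\sa Y_Z,\nu\da=\frac12\sa TZ,\nu\da$, and so $F(t)$ is the flux of $W+8\la Y_Z$ through $\p D_t$. By \eqref{master} and the divergence theorem, for $0<s<t\le1$,
\[
F(t)-F(s)=\int_{D_t\setminus D_s}\left(|\nabla P|^2+Kw^2+4\la K|Z|^2\right).
\]
By (iii) in Lemma \ref{L:Z} the field $Z$ is bounded, and therefore $F(s)=O(s)$. Letting $s\to0$, we arrive at \eqref{mono}.
\end{proof}

\section{Appendix: Geometric and analytic tools}\label{S:app}

We denote by $B(x,s)$ the geodesic ball with center $x$ and radius $s$, and by $|A|$ the measure of a set $A$. By \eqref{K} and the Bishop-Gromov theorem, $s^{-2}|B(x,s)|$ is non-increasing in $s$. We begin with four results from the literature.

\begin{prop}[Li-Schoen \cite{LS}, Cheng-Yau \cite{CY}]\label{P:LS}
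Let $h$ be harmonic in a ball $B(x,s)$ of a complete $n$-dimensional manifold with nonnegative Ricci curvature. Then, for every $p>0$,
\begin{equation}\label{LS}
\sup_{B(x,s/2)}|h|^p\le\frac{C(n,p)}{|B(x,s)|}\int_{B(x,s)}|h|^p,\qquad\quad\sup_{B(x,s/4)}|\nabla h|\le\frac{C(n)}s\sup_{B(x,s/2)}|h| .
\end{equation}
\end{prop}

\begin{prop}[Croke-Karcher \cite{CK}]\label{P:CK}
On a complete surface with $K\ge0$ one has $\inf_x|B(x,1)|>0$.
\end{prop}

\begin{prop}[Cohn-Vossen \cite{CV}, Huber \cite{Hu1, Hu2}]\label{P:Hu}
Suppose that $K\not\equiv0$. Then $\int_MK\le2\pi$, and $M$ is conformally equivalent to $\C$. If we write $g=e^{2\phi}|dz|^2$, then
\begin{equation}\label{normal}
\phi(z)=\phi(0)+\frac1{2\pi}\int_\C\log\frac{|y|}{|z-y|}\;K(y)\,e^{2\phi(y)}\,dy,
\end{equation}
where $dy$ is Lebesgue measure.
\end{prop}

We say that a complete surface has a \emph{conical end} if, outside a compact set, it is isometric to $(\varrho_0,\infty)\times\mathbb S^1$ with the metric $d\varrho^2+a^2\varrho^2d\vt^2$, for some $a>0$. We use the next result only qualitatively, for one such surface at a time.

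\begin{prop}[Limiting absorption, see \cite{Me}]\label{P:Me}
On a surface with a conical end, let $\vf\in C_0^\infty$. As $\ve\to0^+$, the functions $(-\Delta-\la-i\ve)^{-1}\vf$ converge in $L^2_{loc}$, locally uniformly in $\la>0$, to a solution $U$ of $(-\Delta-\la)U=\vf$. For large $\varrho$,
\begin{equation}\label{out}
U=e^{i\sqrt\la\,\varrho}\,\varrho^{-1/2}\,b(1/\varrho,\vt),
\end{equation}
where $b$ is smooth up to $1/\varrho=0$.
\end{prop}

The following lemma is the relative form of the theorem of Calabi and Yau on linear volume growth, see \cite{SY}. We recall its proof.

\begin{lemma}\label{L:vol}
For $0<t\le s$ one has $|B_t|\le12\,\frac ts\,|B_s|$.
\end{lemma}

\begin{proof}
We may assume that $t<d$, where $d=s/3$. Since $M$ is complete and noncompact, there is a point $x$ with $r(x)=d$. Then $B_t\subset B(x,d+t)\setminus B(x,d-t)$ and $B(x,d+t)\subset B_s$. By the Bishop-Gromov theorem,
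\[
|B_t|\le\left(1-\frac{(d-t)^2}{(d+t)^2}\right)|B(x,d+t)|\le\frac{4t}d\,|B_s| .\qedhere
\]
\end{proof}

The next estimates require no upper bound on the curvature.

\begin{lemma}\label{L:loc}
Let $u$ solve \eqref{eq} on $M$ with $\la=1$. For every $x\in M$ and $p>0$,
\begin{equation}\label{loc1}
\sup_{B(x,1/4)}P^{p/2}\le\frac{C(p)}{|B(x,1)|}\int_{B(x,1)}|u|^p .
\end{equation}
If $A\subset M$ is measurable and $A^*=\{x\mid d(x,A)<1\}$, then, with an absolute constant $C$,
\begin{equation}\label{loc2}
\int_AP\le C\int_{A^*}u^2,\qquad\qquad\int_A\left(P^2+|W|\right)\le C\int_{A^*}u^4 .
\end{equation}
\end{lemma}

\begin{proof}
The manifold $M\times\R$ has nonnegative Ricci curvature. On it the function $h(x,t)=e^tu(x)$ is harmonic, and $|\nabla h|^2=e^{2t}P$. The unit ball centered at $(x,0)$ is contained in $B(x,1)\times(-1,1)$. It contains $B(x,\frac12)\times(-\frac12,\frac12)$, so its volume is at least $|B(x,1)|/4$. Thus \eqref{loc1} follows from \eqref{LS}.

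Since $|\nabla\sigma|=2|u||\nabla u|\le P$, we have
\begin{equation}\label{Wb}
|W|\le\tfrac12P|\nabla P|+P^2 .
\end{equation}
Let $\zeta$ be a Lipschitz function with $0\le\zeta\le1$, $\zeta=1$ on $B(x,\frac18)$, $\zeta=0$ outside $B(x,\frac14)$, and $|\nabla\zeta|\le8$. Testing \eqref{B} with $\zeta^2$, we find
\[
\int\zeta^2|\nabla P|^2\le2\int\zeta^2P^2+2\int\zeta|\nabla\zeta||W|\le\frac12\int\zeta^2|\nabla P|^2+C\int_{B(x,1/4)}P^2 .
\]
This inequality, together with \eqref{Wb} and \eqref{loc1} for $p=4$, gives
\[
\int_{B(x,1/8)}\left(P^2+|W|\right)\le C\int_{B(x,1)}u^4 .
\]
From \eqref{loc1} for $p=2$ we also have $\int_{B(x,1/8)}P\le C\int_{B(x,1)}u^2$. Now let $\{x_i\}$ be a maximal $\frac18$-separated subset of $A$. The balls $B(x_i,\frac18)$ cover $A$. The balls $B(x_i,1)$ lie in $A^*$, and they have bounded overlap by the Bishop-Gromov theorem. Summing over $i$, we obtain \eqref{loc2}.
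\end{proof}

We now collect the properties of the field $Z$. The discs $D$ and $D_t$ are those introduced before Definition \ref{D:F}.

\begin{lemma}\label{L:Z}
The following statements hold.
\begin{itemize}
\item[(i)] Along each $\p D_t$, equation \eqref{Z} has exactly one solution. The resulting field $Z$ is smooth on $D\setminus\{x_0\}$.
\item[(ii)] On $\p D_t$ one has $\displaystyle|Z|\le\frac1{4\sin(\kappa(D_t)/2)}\int_{\p D_t}P$.
\item[(iii)] $Z$ is bounded on $D\setminus\{x_0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\gamma(\vt)=\Phi(t\cos\vt,t\sin\vt)$, and fix $\vt_0$. Denote by $\Pi_\vt$ the parallel transport along $\gamma$ from the parameter $\vt$ to the parameter $\vt_0+2\pi$. A solution of the linear equation $\nabla_{\gamma'}Z=S\gamma'$ is $2\pi$-periodic if and only if
\begin{equation}\label{per}
(I-\Pi_{\vt_0})\,Z(\vt_0)=\int_{\vt_0}^{\vt_0+2\pi}\Pi_\vt\,S\gamma'(\vt)\,d\vt .
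\end{equation}
By the Gauss-Bonnet theorem, $\Pi_{\vt_0}$ is a rotation through the angle $\pm\kappa(D_t)$. Since $K(x_0)>0$, we have $0<\kappa(D_t)\le\kappa(D)<2\pi$. Hence $I-\Pi_{\vt_0}$ is invertible, and \eqref{per} determines $Z$ as a smooth function of $(t,\vt_0)$.

\medskip

(ii) The left-hand side of \eqref{per} has length $2\sin(\kappa(D_t)/2)\,|Z(\vt_0)|$. By \eqref{trdet}, the right-hand side has length at most $\frac12\int_{\p D_t}P$.

\medskip

(iii) We work in the coordinates given by $\Phi$, and let $t\to0$. Uniformly in $\vt$ and $\vt_0$, we have $\gamma'=O(t)$, $\Pi_\vt=I+O(t)$ and $S=S(x_0)+O(t)$. Since $\int_{\vt_0}^{\vt_0+2\pi}\gamma'\,d\vt=0$, the right-hand side of \eqref{per} is $O(t^2)$. On the other hand $\kappa(D_t)\ge ct^2$, because $K(x_0)>0$. Therefore $Z=O(1)$.
\end{proof}

Finally, we construct the approximating metrics used in the proof of Theorem \ref{main3}.

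\begin{lemma}\label{L:app}
Suppose that $0<\kappa(M)<2\pi$, and write $g=e^{2\phi}|dz|^2$ on $M=\C$. There are smooth complete metrics $g_j=e^{2\phi_j}|dz|^2$ of nonnegative curvature, each with a conical end, such that $\phi_j\to\phi$ in $C^\infty_{loc}(\C)$. Their total curvatures $\kappa_j$ lie in $(0,2\pi)$ and converge to $\kappa(M)$.
\end{lemma}

\begin{proof}
Let $\zeta_j\in C_0^\infty(\C)$ satisfy $0\le\zeta_j\le1$ and $\zeta_j=1$ on $\{|y|\le j\}$. Define $\phi_j$ by the right-hand side of \eqref{normal}, with $\zeta_jK$ in place of $K$. Then $-\Delta_0\phi_j=\zeta_jKe^{2\phi}$. Thus $g_j$ has nonnegative curvature and $\kappa_j=\int_M\zeta_jK\to\kappa(M)$. We discard the finitely many $j$ for which $\kappa_j=0$. The difference $\phi-\phi_j$ is harmonic in $\{|z|<j\}$, and by \eqref{normal} it is bounded by $C|z|/j$ in $\{|z|\le j/2\}$. This gives the convergence in $C^\infty_{loc}$.

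Let $\beta=\kappa_j/2\pi\in(0,1)$. For large $|z|$ we have $\phi_j=-\beta\log|z|+\operatorname{Re}q(1/z)$, with $q$ holomorphic near $0$. Hence $g_j=|z^{-\beta}e^{q(1/z)}dz|^2$ there. Since $\beta$ is not an integer, termwise integration gives
\[
z^{-\beta}e^{q(1/z)}dz=d\big(z^{1-\beta}G(1/z)\big),
\]
where $G$ is holomorphic near $0$ and $G(0)\ne0$. The function $\xi=z\,G(1/z)^{1/(1-\beta)}$ is a coordinate near infinity. With $\varrho=|\xi|^{1-\beta}$ and $\vt=\arg\xi$, we obtain
\[
g_j=|d\xi^{1-\beta}|^2=d\varrho^2+(1-\beta)^2\varrho^2d\vt^2 .
\]
Therefore $g_j$ is complete and has a conical end.
\end{proof}

\end{document}
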